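\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\bm\xi}
\newcommand{\by}{\mathbf y}
\newcommand{\bv}{\mathbf v}
\newcommand{\bp}{\mathbf p}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\bnu}{\bm\nu}
\newcommand{\bt}{\bm\tau}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Four-Shock Interactions without Symmetry]{Existence and Uniqueness for the Two-Dimensional Four-Shock Riemann Problem for Potential Flow without Symmetry}
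\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the two-dimensional Riemann problem with four-shock interactions for potential flow for all data for which regular reflection is locally possible at the two interaction points. The data need not be small or symmetric, and the detachment case is included. The pseudo-subsonic region is bounded by two transonic free boundaries. We prove that the solution is unique among self-similar solutions of this configuration, that its shocks are convex, and that it depends continuously on the data. This extends the existence theorem of Chen, Cliffe, Huang, Liu, and Wang, which treats symmetric data strictly below the detachment angle. The proof uses the convexity of the shock relation, a projective transformation that fixes both free boundaries, and the scaling invariance of the equation.
\end{abstract}
\maketitle

\section{Introduction}
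This paper deals with the two-dimensional Riemann problem for unsteady potential flow:
\begin{equation}\label{euler}
\partial_t\rho+{\rm div}_{\mathbf x}(\rho\nabla_{\mathbf x}\Phi)=0,\qquad
\partial_t\Phi+\tfrac12|\nabla_{\mathbf x}\Phi|^2+h(\rho)=B.
\end{equation}
Here $\gamma\ge1$, the enthalpy is $h(\rho)=\frac{\rho^{\gamma-1}-1}{\gamma-1}$ (or $\ln\rho$ if $\gamma=1$), and the sound speed is $c=\rho^{(\gamma-1)/2}$. The initial states are constant in four sectors $\Lambda_1,\dots,\Lambda_4$ of opening less than $\pi$, numbered counterclockwise:
\begin{equation}\label{data}
(\rho,\Phi)(0,\mathbf x)=(\rho_i,\,O_i\cdot\mathbf x)\quad\text{in }\Lambda_i,\qquad O_i=(u_i,v_i).
\end{equation}
We call \eqref{data} \emph{four-shock data} if each jump is resolved by a single planar shock and $\max\{\rho_1,\rho_3\}<\min\{\rho_2,\rho_4\}$.

This is one of the configurations in the classification of Zhang--Zheng \cite{ZZ}. Few of them have been solved globally; see Li--Zheng \cite{LZ} for four rarefaction waves and Serre \cite{S} for the Chaplygin gas. The four-shock problem is closely related to regular shock reflection. For potential flow, reflection by a wedge was solved by Chen--Feldman \cite{CF10,CF18}, and Prandtl--Meyer reflection by Elling--Liu \cite{EL08} and Bae--Chen--Feldman \cite{BCF}. Chen--Feldman--Xiang proved that the transonic shocks in those problems are convex \cite{CFX1}, and deduced uniqueness for the wedge problem among solutions with a directional monotonicity property; see \cite{CFX2}.

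The closest result is due to Chen--Cliffe--Huang--Liu--Wang \cite{CCHLW}. They assume that the data are symmetric about a line, which then acts as a wall. They construct a global solution when both incident angles are strictly less than the detachment angle, and determine its regularity and convexity. Up to the invariances of \eqref{euler}, four-shock data depend on four parameters, namely three density ratios and $|O_2-O_4|$. The symmetric data form the hypersurface $\rho_2=\rho_4$.

Our purpose is to treat the whole range of regular reflection. We go beyond \cite[Theorem 2.1]{CCHLW} in three ways:
\begin{enumerate}[\quad(a)]
\item The symmetry assumption is removed. There is then no wall, and there are two free boundaries with different upstream states.
\item The only hypothesis is that regular reflection is algebraically possible at the two interaction points, which is necessary for any solution of this type. In particular, detachment is included.
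\item The solution is unique among solutions of this configuration, with no monotonicity, convexity, or symmetry assumed, and it depends continuously on the data.
\end{enumerate}
We know of no earlier result of any of these kinds for the four-shock problem for \eqref{euler}. We make no claim about data beyond detachment or about uniqueness among all entropy solutions. We also do not extend the description of second derivatives at the sonic arcs in \cite[Theorem 2.2]{CCHLW}.

The proof does not use the iteration scheme of \cite{BCF,CCHLW,CF18}. We write the shock relation with state $(j)$ as $E_j=0$, where $E_j$ is a convex function of the tangent plane of the potential, and prove that $E_j\ge0$ everywhere behind the reflected shocks. Together with the scaling invariance, this inequality gives both uniqueness and the invertibility of the linearized problem. It also controls the gradient at the sonic arcs. A projective partial hodograph transformation maps the two shocks to the sides of a strip, where the method of continuity applies.

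Several ingredients are adapted from earlier work. Cutting the domain slightly inside the sonic circles is an idea of Elling--Liu \cite{EL08}, who use a different boundary condition there. The maximum principle for the pseudo-Mach number is theirs \cite{EL05,EL08}; we use it in the weighted form of \cite{CF18}. Obtaining convexity from maximum principles for first derivatives and plane topology follows \cite{CFX1}. The comparison with constant states in Lemma \ref{lem:order} is close to an argument of Elling \cite{E}, and the uniqueness proof is a variant of Lavrentiev's dilation argument for the Bernoulli problem.

Section 2 formulates the problem and states the main theorems. Section 3 contains the \emph{a priori} estimates. Existence is proved in Section 4, and uniqueness and stability in Section 5. Appendix A contains the algebra of the local theory, and Appendix B states the known results that we use.

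\section{The Riemann Problem and Main Theorems}

\subsection{Mathematical formulation}
We seek $\Phi=t\phi(\bx)$ with $\bx=(\xi,\eta)=\mathbf x/t$. To a $C^1$ function $\phi$ we attach
\[
\bv=(u,v)=D\phi,\quad k=\bx\cdot\bv-\phi,\quad \bp=\bv-\bx,\quad h(\rho)=B+k-\tfrac12|\bv|^2,\quad m=\frac{|\bp|^2}{c^2}.
\]
Thus $\bp$ is the pseudo-velocity and $m$ is the square of the pseudo-Mach number. We write $m[\chi]$, and so on, for the quantities attached to another function $\chi$. System \eqref{euler} becomes
\begin{equation}\label{weak}
{\rm div}(\rho\bp)+2\rho=0,
\end{equation}
which for smooth $\phi$ reads
\begin{equation}\label{pde}
\mathcal N[\phi]:=A:D^2\phi=0,\qquad A=I-c^{-2}\,\bp\otimes\bp.
\end{equation}
It is elliptic where $m<1$. Constant states are the affine functions. We denote state $(i)$ by $\phi_i=O_i\cdot\bx-k_i$, with sound speed $c_i$ and enthalpy $h_i$.

Let $\phi=\phi_j$ on a curve, and let $\bn$ be the unit normal pointing towards state $(j)$. The curve is a \emph{shock with upstream state $(j)$} if $\rho\,\bp\cdot\bn$ is continuous across it and negative, and the downstream density satisfies $\rho>\rho_j$. Equivalently, $\rho>\rho_j$ and
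\begin{equation}\label{ell}
\bv-O_j=\ell\bn,\qquad \ell=\ell(\rho,\rho_j):=\Big(2(h(\rho)-h_j)\frac{\rho-\rho_j}{\rho+\rho_j}\Big)^{1/2}.
\end{equation}
The function $\ell$ increases in $\rho$ and decreases in $\rho_j$. Write \eqref{ell} as $h-h_j=H_j(\ell)$, and set
\[
\sigma=\sigma_j(\ell)=\frac{H_j(\ell)}\ell+\frac\ell2,\qquad q=\sigma-\ell,\qquad z=H_j'(\ell).
\]
On the shock, $\sigma=(\bx-O_j)\cdot\bn$ and $q=-\bp\cdot\bn$ are the upstream and downstream normal speeds. The lemmas and the proposition of this section are proved in Appendix A.

\begin{lemma}\label{lem:shock}
$H_j$ is convex, and $\sigma_j$ maps $(0,\infty)$ onto $(c_j,\infty)$ with $\sigma_j'>0$. Moreover,
\[
0<q<c,\qquad q<z<c^2/q,\qquad \tfrac{\gamma-1}2\,z\ell<c^2 .
\]
\end{lemma}

For an affine function $L=\bv\cdot\bx-k$, define
\[
E_j[L]=K_j(\bv)-k,\qquad K_j(\bv)=H_j(|\bv-O_j|)+\tfrac12|\bv|^2+h_j-B .
\]
For a $C^1$ function, $E_j$ is evaluated on the tangent plane. Then $E_j=H_j(|\bv-O_j|)+h_j-h$, so the relation $\ell=\ell(\rho,\rho_j)$ is $E_j=0$. Whenever $\bv-O_j=\ell\bn$ with $\ell>0$ and $|\bn|=1$, direct substitution gives
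\begin{equation}\label{ident}
E_j[L]=\ell\big(\sigma_j(\ell)-(\bx-O_j)\cdot\bn\big)-(\phi_j-L)(\bx)\qquad\text{for all }\bx.
\end{equation}
The function $K_j$ is strictly convex, with gradient $Z_j=\bv+z\bn$. Hence, if $E_j[L]=0$ and $Z_j$ is computed at $L$, then
\begin{equation}\label{tangent}
E_j[L']\ge(L'-L)(Z_j)\qquad\text{for all affine }L',
\end{equation}
with strict inequality if $DL'\neq DL$.

By \eqref{ell}, the potential has a concave kink at each shock. For four-shock data, therefore, $\Phi(0,\cdot)=\min_iO_i\cdot\mathbf x$, and $O_1O_2O_3O_4$ is a convex quadrilateral. After a Galilean transformation, an orthogonal transformation, and a shift of $B$, we may assume that
\begin{equation}\label{normal}
\phi_2=v_2\eta,\quad \phi_4=v_4\eta,\quad d:=v_4-v_2>0,\quad u_1<0<u_3,\quad\rho_2\ge\rho_4 .
\end{equation}
The incident shocks meet at two points of the $\xi$-axis: $P_5$, where $\phi_1=0$, and $P_6$, where $\phi_3=0$. We seek a weak solution of \eqref{weak} that equals $\bar\phi:=\min_{1\le i\le4}\phi_i$ outside a bounded set. From now on, $j\in\{2,4\}$ and $l\in\{5,6\}$.

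\subsection{Regular reflection configurations}
Let $\mathcal C$ be the set of constant states $L$ that are joined to both upstream states $(2)$ and $(4)$ by shocks, so that $E_2[L]=E_4[L]=0$. For $L\in\mathcal C$, we write $O=(u,v)$ for its velocity, and $\bn_j,\ell_j,q_j,z_j,Z_j$ for the quantities of its two shocks. Set
\[
W_L=\{L\le\min\{\phi_2,\phi_4\}\}.
\]
If $u\ne0$, this is a wedge with vertex $P=(k/u,0)$. Its upper side lies in $\{\eta\ge0\}$ and its lower side in $\{\eta\le0\}$, with outer normals $\bn_2$ and $\bn_4$. By \eqref{tangent},
\begin{equation}\label{key}
L'<L\ \text{ on the segment $[Z_2,Z_4]$ of $L$}\qquad\text{for all distinct }L,L'\in\mathcal C.
\end{equation}

\begin{definition}\label{def:local}
The data \emph{admit regular reflection at $P_5$} if some $L\in\mathcal C$ with $u>0$ has vertex $P_5$, and $\phi_1>\min\{\phi_2,\phi_4\}$ on $W_L\setminus\{P_5\}$. The definition at $P_6$ is the same, with $u<0$ and $\phi_3$.
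\end{definition}

This says that states $(1)$, $(2)$, $L$, $(4)$ fit around $P_5$ in four sectors separated by shocks.

\begin{lemma}\label{lem:collide}
If the data admit regular reflection at $P_5$, then
\begin{equation}\label{collide}
\rho_2v_2<\rho_4v_4.
\end{equation}
Condition \eqref{collide} implies $E_2[\phi_4]>0$, $E_4[\phi_2]>0$, $v_2<c_2$, and $v_4>0$.
\end{lemma}

Under \eqref{collide}, every affine solution of $E_2=E_4=0$ thus belongs to $\mathcal C$.

\begin{proposition}[Local reflection theory]\label{prop:local}
Assume \eqref{collide}. There are $J^{\rm d}>0$ and a continuous family of \emph{weak states} $L^J\in\mathcal C$, $|J|\le J^{\rm d}$, with $k>0$ and $u=Jk$, such that:
\begin{enumerate}[\rm(i)]
\item The open segment $(Z_2,Z_4)$ of $L^J$ meets the upper and lower sides of $W_{L^J}$, at points $Y_2\in\{\eta\ge0\}$ and $Y_4\in\{\eta\le0\}$. In particular, it contains a point $Y\in W_{L^J}$ of the $\xi$-axis.
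\item Each $L\in\mathcal C$ with $u\neq0$ has the same vertex as exactly one $L^J$, and $Ju>0$. Moreover, $W_{L^J}\subseteq W_L$, and $L^J$ has the smaller density unless $L=L^J$.
\end{enumerate}
\end{proposition}

The state $L^0$ is the normal reflection of $(2)$ and $(4)$, and $W_{L^0}$ is a strip. For $J\neq0$ the vertex is $P=(1/J,0)$, and $|J|=J^{\rm d}$ is detachment. Let $T$ denote the triangle $PY_2Y_4$.

We attach to $L^J$, $J\ne0$, an \emph{end} $\Sigma$ and a closed \emph{cap} $C$. If $|P-O|\le c$, then $\Sigma=C=\{P\}$. Otherwise $\Sigma$ is the arc of the sonic circle $\partial B_c(O)$ that separates $P$ from $O$ in the wedge, and $C$ is the part of the wedge between $\Sigma$ and $P$. We shall also approximate the ends by subsonic arcs. Below, a \emph{positive combination} has strictly positive coefficients.

\begin{lemma}\label{lem:arcs}
Fix $\bar J\in(0,J^{\rm d})$. For small $\varepsilon>0$, there are circular \emph{truncating arcs} $\Sigma^\varepsilon$ of radius $R<c$ that join the two sides of $W_{L^J}$ and depend continuously on $J\in[0,\bar J]$. They satisfy $m[L^J]<1$, and for $J>0$ they tend to $\Sigma$ as $\varepsilon\to0$. Each sonic or truncating arc with $J\ge0$ lies in $\{\xi>0\}$, and its unit normal $\bnu$ pointing to the centre satisfies
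\begin{equation}\label{arc}
(Z_j-\bx)\cdot\bnu>0,\qquad(O-\bx)\cdot\bnu>0 .
\end{equation}
If $J>0$, the cap that it cuts off lies in $T\subset\{\xi>0\}$, and $-\bnu$ is a positive combination of $\bn_2$ and $\bn_4$. Finally, if $|P-O|\ge c$ and $\bx\in\Sigma$, then $Z_2-\bx$, $Z_4-\bx$, and $\bx-O$ positively span $\R^2$.
\end{lemma}

The arcs on the left, for $J\le0$, are the mirror images of these. For $J\ne0$ it follows that $(P-\bx)\cdot\bnu<0$ on each arc. It also follows that $\phi_2-L^J$ increases and $\phi_4-L^J$ decreases along the arc from its upper endpoint to its lower one.

\subsection{Admissible solutions and main theorems}
Suppose that the data admit regular reflection at both points. Let $\phi_l=L^{J_l}$ be the weak state with vertex $P_l$, so that $J_6<0<J_5$. Denote its velocity, wedge, triangle, end, and cap by $O_l,W_l,T_l,\Sigma_l,C_l$. By Proposition \ref{prop:local}(ii), Definition \ref{def:local} holds with $L=\phi_l$.

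\begin{definition}[Admissible solutions]\label{def:adm}
A function $\phi$ is an \emph{admissible solution} if there are smooth open arcs $\Gamma_2\subset\{\eta>0\}$ and $\Gamma_4\subset\{\eta<0\}$ such that $\Sigma_5\cup\Gamma_2\cup\Sigma_6\cup\Gamma_4$ is a Jordan curve, its interior $\Omega$ satisfies $\cl\Omega\cap C_l=\Sigma_l$, and:
\begin{enumerate}[\rm(i)]
\item $\phi\in C^1(\cl\Omega)$. In $\cl\Omega\setminus(\Sigma_5\cup\Sigma_6)$, it is a smooth solution of \eqref{pde} with $\rho>0$ and $m<1$.
\item $\Gamma_j$ is a shock with upstream state $(j)$ outside $\Omega$.
\item $\phi=\phi_l$ and $D\phi=O_l$ on $\Sigma_l$.
\item $\phi=\phi_l$ in $C_l$, and $\phi=\bar\phi$ outside the \emph{lens} $\mathcal L:=\cl\Omega\cup C_5\cup C_6$.
\end{enumerate}
\end{definition}

\begin{theorem}[Existence]\label{thm:exist}
Let $\gamma\ge1$. For all four-shock data that admit regular reflection at $P_5$ and $P_6$, there is an admissible solution. It is a weak solution of \eqref{weak} in $\R^2$, and all discontinuities of its gradient are shocks.
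\end{theorem}

\begin{theorem}[Uniqueness and stability]\label{thm:unique}
The admissible solution is unique. On the set of data in Theorem \ref{thm:exist}, it depends continuously on the data in $W^{1,p}_{\rm loc}(\R^2)$ for every $p<\infty$.
\end{theorem}

\begin{theorem}[Convexity and bounds]\label{thm:convex}
The lens of the admissible solution is convex. In it,
\[
\max\{\phi_5,\phi_6\}\le\phi\le\min\{\phi_2,\phi_4\},\qquad E_2[\phi]\ge0,\qquad E_4[\phi]\ge0 .
\]
If $|P_l-O_l|\ge c_l$, then $|D\phi-O_l|\le C\dist(\cdot,\Sigma_l)$ in $\Omega$.
\end{theorem}

\begin{remark}
For symmetric data, \cite[Proposition 2.6]{CCHLW} provides the reflected states for all incident angles $\theta_1,\theta_2\in(0,\theta^{\rm d}]$ below the vacuum angle. The incident shocks lean away from the $\eta$-axis and the reflected shocks towards it, so Definition \ref{def:local} holds. For $\theta_1,\theta_2\in(0,\theta^{\rm d})$, the solutions of \cite[Theorems 2.1--2.2]{CCHLW}, extended evenly in $\eta$, satisfy Definition \ref{def:adm}. Hence those solutions are unique, depend continuously on the angles, and persist at the detachment angle.
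\end{remark}

\section{Uniform Estimates for Admissible and Truncated Solutions}

States $(1)$ and $(3)$ play no role inside the lens. We therefore fix only states $(2)$ and $(4)$ with \eqref{collide}, and weak states $\phi_l=L^{J_l}$ with $J_6<0<J_5$.

A \emph{truncated solution} is defined as in Definition \ref{def:adm}, with $\Sigma_l$ and $C_l$ now denoting truncating arcs and their caps, and without the condition $D\phi=O_l$. In its place we require that $\phi$ be smooth in $\cl\Omega$ except at the four corners, that $\rho>0$, $m<1$, and $k>0$ in $\cl\Omega$, and that $\bv\ne O_j$ on $\cl{\Gamma_j}$.

In this section, a \emph{solution} is admissible or truncated. We write $\hat\phi$ for the function equal to $\phi$ in $\mathcal L$ and to $\min\{\phi_2,\phi_4\}$ elsewhere, and we set $w_j=\phi_j-\hat\phi$. Let $\bt$ denote a unit tangent to $\partial\Omega$. Since $Dk=D^2\phi\,\bx$, we have $DE_j=D^2\phi\,(Z_j-\bx)$. Differentiating $E_j=0$ along the shock gives
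\begin{equation}\label{oblique}
D^2\phi(\bb,\bt)=0\ \text{ on }\Gamma_j,\qquad\text{where }\ \bb=Z_j-\bx=\bp+z\bn,\quad \bb\cdot\bn=z-q>0.
\end{equation}

\subsection{Monotonicity and convexity}

\begin{lemma}\label{lem:order}
We have $w_j>0$ in the interior of $\mathcal L$, and $\phi\ge L^J$ in $\mathcal L$ for all $J\in[J_6,J_5]$. On a truncating arc,
\begin{equation}\label{lambda}
\bv=O_l+\lambda\bnu,\qquad\lambda\ge0,\qquad\phi_{\bt\bt}=-\lambda/R,\qquad E_2,E_4\ge0,
\end{equation}
and $\lambda=0$ at the corners.
\end{lemma}

\begin{proof}
On $\partial\Omega$, $w_j$ is nonnegative and not identically zero. The first claim follows from the strong maximum principle.

Let $J\in[J_6,J_5]$. Then $L^J(P_l)\le0=\phi_l(P_l)$, so \eqref{key} gives $L^J\le\phi_l$ on $T_l\supseteq C_l$. A negative minimum of $\phi-L^J$ would therefore be attained at a point of some $\Gamma_j$. At that point $DL^J-\bv$ is a nonnegative multiple of $\bn$, so $DL^J-O_j=\ell'\bn$ with $\ell'\ge\ell$. By \eqref{ident},
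\[
\phi-L^J=\phi_j-L^J=\ell'\big(\sigma_j(\ell')-\sigma_j(\ell)\big)\ge0
\]
there, which is a contradiction.

The first three relations in \eqref{lambda} hold because $\phi-\phi_l$ is nonnegative and vanishes on the arc. By \eqref{tangent}, $E_j\ge\lambda\,\bnu\cdot(Z_j-\bx)$, where $Z_j$ belongs to $\phi_l$. Now \eqref{arc} gives $E_j\ge0$. It also gives $\lambda=0$ at the corners, where one of $E_2,E_4$ vanishes.
\end{proof}

In particular, $D\phi$ takes both values $O_5\ne O_6$. Since $\phi$ is analytic in $\Omega$, it is not affine in any open subset.

\begin{lemma}\label{lem:max}
Let $G=G(\bv,k)$ be smooth, and set $\be=G_{\bv}+G_k\bx$. Suppose that $G$, as a function on $\cl\Omega$, has a local minimum at a point $\bx_0$ where $\be\ne0$. Then $\bx_0\notin\Omega$. If $\bx_0\in\Gamma_j$, then $\be$ is not tangent to $\Gamma_j$. If $\bx_0$ is an interior point of a truncating arc, then $\be\cdot\bnu\ge0$.
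\end{lemma}

\begin{proof}
We have $DG=D^2\phi\,\be$. Near a point of one of the three kinds, ellipticity in two variables gives $|D^2\phi|\le C|DG|$. Differentiating \eqref{pde} gives $|A:D^2G|\le C|D^2\phi|\le C|DG|$. As $G$ is not locally constant, the strong maximum principle excludes $\bx_0\in\Omega$. On the boundary, Hopf's lemma shows that $DG$ is a positive multiple of the inner normal.

If $\be\parallel\bt$ on $\Gamma_j$, then $\phi_{\bt\bt}=0$. With \eqref{oblique} this gives $D^2\phi\,\bt=0$, so $DG=0$, which is false. If $\be\cdot\bnu<0$ on an arc, then $D^2\phi(\be,\be)<0$, $D^2\phi(\be,\bt)=0$, and $\phi_{\bt\bt}\le0$. This contradicts \eqref{pde}.
\end{proof}

\begin{proposition}\label{prop:convex}
In $\cl\Omega$ we have $k>0$ and $J_6\le u/k\le J_5$. The sets $\Omega$ and $\mathcal L$ are convex.
\end{proposition}

\begin{proof}
We study $\Theta=\arg(k+iu)$. Set $\Theta_l=\arctan J_l$.

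\step1 \emph{There is a continuous branch of $\Theta$ on $\cl\Omega$ with $\Theta\le\Theta_5$ on $\Sigma_5$ and $\Theta\ge\Theta_6$ on $\Sigma_6$, with equality except at interior points of truncating arcs.}

For a truncated solution, take $\Theta=\arctan(u/k)$. On $\Sigma_l$ we have $ku_l-uk_l=\lambda u_l(\bx-P_l)\cdot\bnu$, which gives the claim.

Now let $\phi$ be admissible. On $\Gamma_j$, $(k,u)=\ell(\bx\cdot\bn,\be_1\cdot\bn)$ with $\be_1=(1,0)$, and this is nonzero because $\eta\ne0$. Suppose that $k=u=0$ at a point of $\Omega$. The tangent plane there is $v\eta$, and $v\notin[v_2,v_4]$ because $w_2,w_4>0$. Thus $\phi-v\eta$ is a nonzero multiple of $f=\beta w_2-(1-\beta)w_4$ for some $\beta\in(0,1)$, and $f$ has a critical zero. But $f$ is negative on $\Gamma_2$, positive on $\Gamma_4$, and monotone on the ends. This contradicts Lemma \ref{rado}.

So $\Theta$ has a continuous branch, which is constant on each end. On the segment $\Omega\cap\{\eta=0\}$, $u=0$ implies $k=-\phi>0$. We may therefore take $|\Theta|<\pi$ on this segment, and then $\Theta=\Theta_l$ on $\Sigma_l$.

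\step2 For $G=\Theta$, the vector $\be$ is a positive multiple of $k\be_1-u\bx$. It can vanish only at a point of the $\xi$-axis where $\phi=0$, that is, at $P_5$ or $P_6$. On $\Gamma_j$, with $\bn=(n^1,n^2)$,
\[
k\be_1-u\bx=\ell\eta\,(n^2,-n^1).
\]
This vector is tangent to $\Gamma_j$ and points from $\Sigma_6$ towards $\Sigma_5$. On a truncating arc, $(k\be_1-u\bx)\cdot\bnu=u_l(P_l-\bx)\cdot\bnu$, which is negative for $l=5$ and positive for $l=6$.

Apply Lemma \ref{lem:max} to $\pm\Theta$. Every local maximum of $\Theta$ lies on $\Sigma_5$ or has the value $\Theta_6$. Every local minimum lies on $\Sigma_6$ or has the value $\Theta_5$. Hence $\Theta_6\le\Theta\le\Theta_5$, which is the first assertion.

\step3 Suppose that $\bx'$ precedes $\bx''$ on $\Gamma_j$, oriented from $\Sigma_6$ to $\Sigma_5$, and that $\Theta(\bx')>\theta>\Theta(\bx'')$. The component of $\{\Theta>\theta\}$ in $\cl\Omega$ containing $\bx'$ contains a local maximum, so it meets $\Sigma_5$. Likewise, the component of $\{\Theta<\theta\}$ containing $\bx''$ meets $\Sigma_6$. This gives two disjoint paths in $\cl\Omega$ whose endpoints interlace on $\partial\Omega$, which is impossible.

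Thus $\Theta$ is nondecreasing along $\Gamma_j$, so $D^2\phi(\be,\be)=\be\cdot D\Theta\ge0$. Since $\phi-\phi_j$ vanishes on $\Gamma_j$, the curvature of $\Gamma_j$ is $\phi_{\bt\bt}/\ell\ge0$. At its endpoints, $\Gamma_j$ is tangent to the sides of $W_5$ and $W_6$. Hence $\Omega$ and $\mathcal L$ are locally convex, and therefore convex.
\end{proof}

If $E_4\ge0=E_2$, then $|\bv-O_4|\ge\ell(\rho,\rho_4)\ge\ell(\rho,\rho_2)=|\bv-O_2|$, so $v<v_4$. This applies to states $(5)$ and $(6)$. Along $\Gamma_4$, the normal $\bn$ therefore turns monotonically from the third quadrant to the fourth. In particular, $v<v_4$ on $\Gamma_4$.

\begin{proposition}\label{prop:E}
$E_2\ge0$ and $E_4\ge0$ in $\mathcal L$. For an admissible solution, also $v\le v_4$ in $\mathcal L$.
\end{proposition}

\begin{proof}
We treat $E_2$; the proof for $E_4$ is the same.

\step1 \emph{$E_2\ge0$ on $\partial\Omega$.} Only $\Gamma_4$ needs attention. Let $L'$ be the tangent plane at $\bx_0\in\Gamma_4$, let $J=(u/k)(\bx_0)$, and let $L=L^J$. Denote the values of $k$ for $L'$ and $L$ by $k'$ and $k''$. The affine functions $(L'-\phi_4)/k'$ and $(L-\phi_4)/k''$ both equal $J\xi-1$ on the $\xi$-axis. At $\bx_0$, the first is zero and the second is nonpositive by Lemma \ref{lem:order}. So the first dominates the second in $\{\eta\le0\}$.

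At the point $Y_4$ of $L$, where $L=\phi_4$, this gives $(L'-L)(Y_4)\ge0$. By \eqref{tangent}, $(L'-L)(Z_4)\le E_4[L']=0$. Since $Y_4\in(Z_2,Z_4)$, we obtain $E_2[L']\ge(L'-L)(Z_2)\ge0$.

\step2 \emph{$\bv\ne O_2$ in $\cl\Omega$.} Where $\bv=O_2$ we have $E_2=-w_2$. By Step 1, a boundary point with $\bv=O_2$ would lie on $\cl{\Gamma_2}$, where $\bv\ne O_2$.

Next, $w_2$ vanishes on $\Gamma_2$ and increases downwards along each end. On $\Gamma_4$ it equals $-d\eta$, which first increases and then decreases, because $n^1$ has the sign of $\Theta$. So the superlevel sets of $w_2$ on $\partial\Omega$ are connected. By Lemma \ref{rado}, $Dw_2\ne0$ in $\Omega$.

\step3 Write $\bv-O_2=\ell\bn$ throughout $\cl\Omega$, and put $F(\ell)=\ell\sigma_2(\ell)$, so that $\ell F'>F$. Let
\[
G=1-\frac{E_2}{F(\ell)}=\frac{k-O_2\cdot(\bv-O_2)}{F(\ell)},\qquad\text{for which}\quad F\be=\bx-O_2-GF'\bn .
\]
By \eqref{ident}, $F\,\be\cdot\ell\bn=-w_2-G(\ell F'-F)$, which is negative where $G>0$. By Lemma \ref{lem:max}, $G$ has no positive maximum in $\Omega$. Step 1 now gives $G\le1$, that is, $E_2\ge0$.

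Finally, for an admissible solution we now have $v<v_4$ on all of $\partial\Omega$, and Lemma \ref{lem:max} applies to $-v$.
\end{proof}

\subsection{Uniform lower bound for the shock strength}
Let $\mathcal I$ be the union of the two closed half-lines of the $\xi$-axis that extend outwards from $P_5$ and $P_6$.

\begin{lemma}\label{lem:touch}
Let $\chi$ be $C^1$, and let $\hat\phi-\chi$ have the local maximum $0$ at $\bx_0\notin\mathcal I$. Then one of the following holds at $\bx_0$:
\begin{enumerate}[\rm(a)]
\item $\chi=\phi_j$ and $E_j[\chi]\le0$ for some $j$.
\item $\bx_0\in C_l$ and $D\chi=O_l$ for some $l$.
\item $\bx_0\in\Omega$, $m[\chi]\le1$, and, if $\chi$ is $C^2$, $\mathcal N[\chi]\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\bx_0\in\partial\mathcal L$, then $\hat\phi=\min\{\phi_j,L\}+o(|\bx-\bx_0|)$ for an affine $L$ with $E_j[L]=0$. The tangent plane of $\chi$ is thus a convex combination of $\phi_j$ and $L$, and (a) follows from the convexity of $E_j$. If $\bx_0\in C_l$ is interior to $\mathcal L$, then $\chi\ge\phi_l$ nearby with equality at $\bx_0$, which gives (b). The other cases are immediate.
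\end{proof}

For the rest of this section, consider a sequence of solutions whose states $(2),(4),(5),(6)$ converge to states of the same kind. All constants are uniform along the sequence.

By Lemma \ref{lem:order}, $\mathcal L$ lies in the bounded set $W_5\cap W_6\cap W_{L^0}$, and $\phi$ is bounded there. We also have
\begin{equation}\label{bernoulli}
h(\rho)+\tfrac12|\bp|^2=h_2+\tfrac12|\bx-O_2|^2+w_2
\end{equation}
and $|\bp|\le c$ in $\Omega$. Hence $C^{-1}\le\rho\le C$ and $|\bv|\le C$. The functions $\hat\phi$ are therefore uniformly Lipschitz.

\begin{proposition}\label{prop:strength}
Every locally uniform limit of the functions $\hat\phi$ is negative on the open segment $(P_6,P_5)$. There is $\delta>0$ such that $\ell\ge\delta$ on $\Gamma_2\cup\Gamma_4$ and $k\ge\delta$ in $\cl\Omega$.
\end{proposition}

\begin{proof}
In Steps 1--3, $\hat\phi$ and $w_j$ refer to a subsequential limit. For $C^2$ functions $\chi$, the conditions on $\chi$ in Lemma \ref{lem:touch} pass to the limit: add $|\bx-\bx_0|^4$ to make the maximum strict, and use nearby maxima of the approximations.

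\step1 Suppose that $\hat\phi=0$ at a point of $(P_6,P_5)$. Write $L^0=v_0\eta-k_0$, where $v_2<v_0<v_4$ and $k_0>0$. For $b$ near $v_0$, the function $\chi=b\eta-\eta^2$ touches $\hat\phi$ from above at that point. Since $E_j[\chi]$ is near $k_0$ and $u_l\ne0$, alternatives (a) and (b) fail. Alternative (c) forces $b^2=c^2=1+(\gamma-1)(B-b^2/2)$. This cannot hold for an interval of values of $b$.

\step2 \emph{$w_2>0$ in the open disc $\mathcal D=B_{c_2}(O_2)$.} The closed disc misses $\mathcal I$, because $|P_l-O_2|\ge\sigma>c_2$. Let $\chi$ touch $\hat\phi$ from above at a point of $\cl{\mathcal D}$, with $\chi$ close to $\phi_2$ in $C^1$ and $D\chi\ne O_2$. Then (b) fails. Alternative (a) fails for $j=4$ because $E_4[\phi_2]>0$. It fails for $j=2$ by \eqref{ident}, because $\sigma_2>c_2\ge|\bx-O_2|$. Hence
\begin{equation}\label{super}
\mathcal N[\chi]\ge0\quad\text{at the touching point.}
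\end{equation}

Since $v_2<c_2$, the disc $\mathcal D$ meets $\{\eta<0\}$, where $w_2>0$. If $w_2$ vanishes somewhere in $\mathcal D$, choose a disc $B_r(X)\Subset\mathcal D$ in which $w_2>0$ and whose boundary contains a zero of $w_2$. Let $f=\epsilon(e^{-N|\bx-X|^2}-e^{-Nr^2})$. For small $\epsilon$, $f-w_2$ has a nonnegative local maximum $f_*$ in $\{r/2<|\bx-X|\le r\}$. The matrix $A[\phi_2]$ is positive definite on $\cl{B_r(X)}$. So, for $N$ large and then $\epsilon$ small, $\chi=\phi_2-f+f_*$ violates \eqref{super}.

\step3 \emph{$w_2>0$ on $\partial\mathcal D$.} Write $|\bx-O_2|=c_2(1-x)$, and for $-\epsilon^3<x\le\frac1{10}$ set
\[
V(x)=\epsilon(x+\epsilon^3)^{2/3},\qquad f=c_2^2\int_0^xV .
\]
For small $\epsilon$ we have $V\le\frac1{10}$, and $f<w_2$ on $\{x=\frac1{10}\}$ by Step 2. If $w_2$ vanishes somewhere on $\partial\mathcal D$, then $f-w_2$ has a nonnegative local maximum $f_*$ at a point with $0\le x<\frac1{10}$.

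At that point, $\chi=\phi_2-f+f_*$ has a radial pseudo-velocity of length $c_2(1-x-V)$, and $c[\chi]\ge c_2$ by \eqref{bernoulli}. Hence $1-m\ge(x+V)(2-x-V)$. Also $V\ge\epsilon^3$, so $(x+V)V'\ge\frac23V$. Therefore
\[
\mathcal N[\chi]=-(1-m)V'+\frac V{1-x}\le\Big(-\frac23\cdot\frac95+\frac{10}9\Big)V<0,
\]
which contradicts \eqref{super}. In the same way, $w_4>0$ on $\cl{B_{c_4}(O_4)}$.

\step4 We return to the sequence. By Steps 2--3, on $\Gamma_j$ we have $c_j+\delta\le|\bx-O_j|\le|\bp|+\ell\le c+\ell$. Since $c\to c_j$ as $\ell\to0$, this bounds $\ell$ from below.

By Step 1, $k(0)=-\phi(0)$ is bounded from below, and $\mathcal L$ contains a fixed disc about the origin. By convexity, $k=\ell\,\bx\cdot\bn$ is then bounded from below on $\cl{\Gamma_j}$. For $G=k$ we have $\be=\bx$, and $\bx\cdot\bnu<0$ on the arcs because $0\in\Omega$. By Lemma \ref{lem:max}, the minimum of $k$ is attained at the origin or on $\cl{\Gamma_2}\cup\cl{\Gamma_4}$.
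\end{proof}

\subsection{Uniform estimate for the ellipticity}

\begin{proposition}\label{prop:elliptic}
There are $\delta>0$ and $C_*\ge1$ with the following property. If $g\ge0$, $\|g\|_{C^2(\R^2)}\le\delta$, and $C_*(g+|Dg|)\le1-m[\phi_l]$ on $\Sigma_l$ for $l=5,6$, then $m+g\le1$ in $\cl\Omega$.
\end{proposition}

\begin{proof}
Suppose that $m+g$ has a maximum greater than $1$ at $\bx_0$. Then $0\le1-m<g\le\delta$ there. The point $\bx_0$ is not a corner or a point of an untruncated end, since $m=m[\phi_l]$ at such points. With $\kappa=2+(\gamma-1)m$, differentiation gives
\begin{equation}\label{Dm}
c^2Dm=\kappa\,D^2\phi\,\bp-2\bp .
\end{equation}
Choose orthonormal coordinates in which $\bp(\bx_0)=(|\bp|,0)$. At $\bx_0$, \eqref{Dm} and \eqref{pde} read
\begin{equation}\label{hess}
\kappa\phi_{11}=2+\frac{c^2m_1}{|\bp|},\qquad\kappa\phi_{12}=\frac{c^2m_2}{|\bp|},\qquad\phi_{22}=-(1-m)\phi_{11}.
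\end{equation}

\step{Case 1} $\bx_0\in\Omega$. Here $Dm=O(\delta)$, so $D^2\phi={\rm diag}(2/\kappa,0)+O(\delta)$. Write $A=I-m\,\hat\bp\otimes\hat\bp$ with $\hat\bp=\bp/|\bp|$. Since $\partial_1\hat\bp$ is bounded and orthogonal to $\hat\bp$,
\[
A:D^2(\partial_1\phi)=m_1\phi_{11}+2m\,D^2\phi(\hat\bp,\partial_1\hat\bp)=O(\delta).
\]
Differentiating \eqref{Dm}, we obtain
\[
c^2A:D^2m=A:\big((\kappa D^2\phi-2I)(D^2\phi-I)\big)+O(\delta)=2+O(\delta).
\]
For small $\delta$, this contradicts $A:D^2(m+g)\le0$.

\step{Case 2} $\bx_0\in\Gamma_j$. For some $t$ with $q^2+t^2=|\bp|^2$, we have
\[
|\bp|\bn=(-q,t),\qquad|\bp|\bt=(t,q),\qquad|\bp|\bb=(|\bp|^2-zq,\;zt).
\]
Since $D(m+g)$ is a nonnegative multiple of $\bn$, \eqref{hess} gives, for some $x\ge0$,
\[
\kappa\phi_{11}=2-xq+O(\delta),\qquad\kappa\phi_{12}=xt+O(\delta),\qquad\phi_{22}=(1+x)O(\delta).
\]
Substituting into \eqref{oblique} yields
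\[
t\big(2(|\bp|^2-zq)+xzt^2\big)=(1+x)O(\delta).
\]
By Lemma \ref{lem:shock} and Proposition \ref{prop:strength}, $c^2-zq$ has a positive lower bound. For small $\delta$, so do $|\bp|^2-zq$ and $t^2\ge|\bp|^2-zq$. This is a contradiction.

\step{Case 3} $\bx_0$ is an interior point of a truncating arc. Write $\bnu=(\nu_1,\nu_2)$; then $\nu_1>0$ by \eqref{arc} and \eqref{lambda}. For some $x\ge0$, we have $\kappa\phi_{11}=2-x\nu_1$ and $\kappa\phi_{12}=-x\nu_2$, up to errors $O(|Dg|)$. Hence
\[
-\frac{\kappa\lambda}R=\kappa\phi_{\bt\bt}=\nu_2^2(2+x\nu_1)-(1-m)\nu_1^2(2-x\nu_1)+O(|Dg|)\ge-2g-C|Dg| .
\]
Thus $\lambda\le C(g+|Dg|)$. For large $C_*$, we get $m+g\le m[\phi_l]+C\lambda+g\le1$, again a contradiction.
\end{proof}

\section{Continuity Method and Existence of Admissible Solutions}

\subsection{Mapping into a strip}
Set
\begin{equation}\label{strip}
w=\frac{w_2+w_4}d,\qquad\by=(y_1,y_2)=\frac\bx w,\qquad U(\by)=\frac1w .
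\end{equation}
Then $w_2=\frac d2w(1-y_2)$, $w_4=\frac d2w(1+y_2)$, and $w-\bx\cdot Dw=2k/d>0$. So $|\by|$ increases strictly along rays from the origin. The map $\bx\mapsto\by$ is therefore a homeomorphism of $\mathcal L\setminus\{P_5,P_6\}$ onto the strip $\{|y_2|\le1\}$.

With $U^*=U-\by\cdot DU$ and $S=I+\by\otimes DU/U^*$, the chain rule gives
\begin{equation}\label{chain}
k=\frac d{2U^*},\qquad\bv=\frac{O_2+O_4}2+k\,DU,\qquad D^2\phi=kU\,S^{\top}D^2U\,S .
\end{equation}
State $(l)$ becomes an affine function $U^{(l)}$. At corresponding points,
\begin{equation}\label{diff}
U-U^{(l)}=U(\phi-\phi_l)/k_l .
\end{equation}
For state $(l)$, the map \eqref{strip} is projective and sends rays from $P_l$ to horizontal lines. The truncating arcs thus become smooth graphs over $y_2\in[-1,1]$, one on each side of $\{y_1=0\}$. They cut out of the strip a convex domain $\mathcal Q$ with four corners of angle in $(0,\pi)$. This domain does not depend on the solution.

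On $y_2=\pm1$, with $j=2$ for the upper sign and $j=4$ for the lower, we have
\[
\bv-O_j=k\mathbf N,\qquad\mathbf N=\big(U_{y_1},\,\pm(U-y_1U_{y_1})\big),\qquad\bx\cdot\mathbf N=1 .
\]
By \eqref{ident}, the shock condition is $\sigma_j(k|\mathbf N|)=(1-\mathbf N\cdot O_j)/|\mathbf N|$. This determines $k$, and hence $U_{y_2}=\pm(U-y_1U_{y_1}-\frac d{2k})$, as a smooth function of $\mathbf N$. The truncated problem becomes
\begin{equation}\label{fixed}
\mathsf a(\by,U,DU):D^2U=0\ \text{ in }\mathcal Q,\qquad U_{y_2}=g_j(\mathbf N)\ \text{ on }y_2=\pm1,\qquad U=U^{(l)}\ \text{ on the arcs}.
\end{equation}
Here $\mathsf a=SAS^\top$ is smooth and positive definite, and $g_j$ is smooth, under the open conditions
\begin{equation}\label{open}
U,\,U^*,\,\rho>0\ \text{ and }\ m<1\ \text{ in }\cl{\mathcal Q},\qquad1-\mathbf N\cdot O_j>c_j|\mathbf N|>0\ \text{ on }y_2=\pm1 .
\end{equation}

Conversely, let $U\in C^1(\cl{\mathcal Q})$ be smooth away from the corners and satisfy \eqref{fixed}--\eqref{open}. Extend it to the strip by $U^{(5)}$ and $U^{(6)}$. Then $|\by|/U$ increases strictly along rays, so $\by\mapsto\by/U$ is injective, and $U$ defines a truncated solution.

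At the corners we use the following barrier. Consider a sector of opening less than $\pi$ with vertex $\mathbf x=0$, and let $\bnu$ be the inner normal of one side. Choose $\mathbf a$ with $\mathbf a\cdot\mathbf x\ge2|\mathbf x|$ in the sector, and set
\begin{equation}\label{barrier}
\Psi=\Psi_1^{1+\alpha},\qquad\Psi_1=\bnu\cdot\mathbf x+\epsilon_0(\mathbf a\cdot\mathbf x-|\mathbf x|).
\end{equation}
Then $\epsilon_0|\mathbf x|\le\Psi_1\le C|\mathbf x|$ and $D\Psi_1=\bnu+O(\epsilon_0)$. The Hessian $D^2\Psi_1$ has eigenvalues $0$ and $-\epsilon_0/|\mathbf x|$. Suppose we are given ellipticity constants, and a bounded set of vectors $\bb$ with $\bb\cdot\bnu$ bounded below by a positive constant. Take first $\epsilon_0$ and then $\alpha$ small. For all these $\bb$ and all matrices $\mathsf a$ with these ellipticity constants,
\begin{equation}\label{barrier2}
\bb\cdot D\Psi\ge C^{-1}|\mathbf x|^\alpha,\qquad\mathsf a:D^2\Psi\le-C^{-1}|\mathbf x|^{\alpha-1}.
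\end{equation}

\subsection{Scaling and the linearized problem}
For $\vartheta>0$, put $s=\vartheta^{(\gamma-1)/2}$ and define $\phi^\vartheta$ by
\begin{equation}\label{scale}
(\phi_2-\phi^\vartheta)(O_2+s\mathbf x)=s^2(\phi_2-\phi)(O_2+\mathbf x)+h(\vartheta\rho_2)-h_2 .
\end{equation}
This is an order-preserving group of transformations. It multiplies $\rho$ by $\vartheta$, and it multiplies $\bv-O_2$, $\bp$, and $c$ by $s$. It therefore preserves $m$ and equation \eqref{pde}. With $\mathbf x=\bx-O_2$, its generator $f_0[\phi]=-\partial_\vartheta\phi^\vartheta|_{\vartheta=1}$ is
\begin{equation}\label{gen}
\begin{aligned}
f_0[\phi]&=c_2^2+\tfrac{\gamma-1}2\big(2w_2+\mathbf x\cdot(\bv-O_2)\big)=c^2+\tfrac{\gamma-1}2\,\bp\cdot(\bv-O_2)\\
&=\tfrac12(c^2+c_2^2)+\tfrac{\gamma-1}2\big(w_2+\tfrac12|\bv-O_2|^2\big),
\end{aligned}
\end{equation}
where we used \eqref{bernoulli}. In particular, $f_0[\phi]>0$ wherever $\phi\le\phi_2$.

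Let $r$ be the distance to the corners of $\mathcal Q$. Denote by $C^n_\beta$ the weighted H\"older space of functions with $|D^if|\le Cr^{\beta-i}$ for $i\le n$, and with $[D^nf]_{1/2}\le Cr^{\beta-n-1/2}$ on the $r/2$-neighbourhood of each point. Let
\[
\mathcal X_\alpha=\{f\in C^2_{1+\alpha}(\mathcal Q):f=0\text{ on the arcs}\},\qquad
\mathcal Y_\alpha=C^0_{\alpha-1}(\mathcal Q)\times C^1_\alpha(\partial\mathcal Q\cap\{|y_2|=1\}).
\]
Let $\bar U$ interpolate between $U^{(6)}$ and $U^{(5)}$ by a fixed cutoff in $y_1$, so that $\bar U=U^{(l)}$ near the arcs.

\begin{lemma}\label{lem:linear}
Let $U$ come from a truncated solution, with $U-\bar U\in\mathcal X_{\alpha'}$ for some $\alpha'>0$. Alternatively, let $J_5=J_6=0$ and $U=\bar U$. For small $\alpha>0$, the linearization of \eqref{fixed} at $U$ is an isomorphism from $\mathcal X_\alpha$ to $\mathcal Y_\alpha$.
\end{lemma}

\begin{proof}
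\step1 \emph{The index is zero.} The principal part is $\mathcal A_0f=(\mathsf a:D^2f,\,\bm\beta\cdot Df)$, with $\bm\beta$ oriented outwards. The vector $\bm\beta$ is a positive multiple of the image of $\bb=Z_j-\bx$ under $\bx\mapsto\by$. By \eqref{arc}, at each corner it has a positive component along the inner normal of the arc.

So \eqref{barrier2} applies, and the maximum principle gives $|f|\le C(\sup|f|+\|\mathcal A_0f\|_{\mathcal Y_\alpha})\,r^{1+\alpha}$. Scaled Schauder estimates then give
\[
\|f\|_{\mathcal X_\alpha}\le C\big(\sup|f|+\|\mathcal A_0f\|_{\mathcal Y_\alpha}\big).
\]
The operator $\mathcal A_0$ is injective by the maximum principle and Hopf's lemma, so the term $\sup|f|$ can be dropped by compactness.

The same estimate holds while we deform $\mathsf a$ and $\bm\beta$ linearly to smooth coefficients with the same corner values. For those coefficients, Lemma \ref{mixed} solves the problem for smooth data vanishing near the corners, and the barrier shows that the solution is in $\mathcal X_\alpha$. General data follow by bounded approximation. By the method of continuity, $\mathcal A_0$ is an isomorphism. The remaining terms of the linearization gain one derivative and a positive power of $r$, so they are compact.

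\step2 \emph{The kernel is trivial.} Let $f$ be in the kernel. The corresponding variation of $\phi$ at fixed $\bx$ is $\psi=kf/U$. It is continuous on $\cl\Omega$, vanishes on the arcs, and solves the linearization of \eqref{pde}. The shock is displaced by $-\psi/\ell$ in the direction $\bn$. Linearizing $E_j=0$ therefore gives
\[
\mathcal B\psi:=\bb\cdot D\psi+\big(1-\ell^{-1}\partial_{\bn}E_j\big)\psi=0\qquad\text{on }\Gamma_j .
\]
The function $f_0=f_0[\phi]$ is a positive solution of the same linearized equation, and $Df_0=\frac{\gamma-1}2(D^2\phi\,\mathbf x-(\bv-O_2))$. Since $D^2\phi\,\bb=(\partial_{\bn}E_j)\bn$ on $\Gamma_j$, \eqref{gen} gives
\[
\mathcal Bf_0=\Big(c^2-\tfrac{\gamma-1}2\,z\,\bn\cdot(\bv-O_2)\Big)-\frac{\partial_{\bn}E_j}\ell\,f_0[\phi_j].
\]
We have $\bn\cdot(\bv-O_2)\le\ell$, because $\bn$ points downwards on $\Gamma_4$. So the bracket is positive by Lemma \ref{lem:shock}. Also $\partial_{\bn}E_j\le0$ by Proposition \ref{prop:E}, and $f_0[\phi_j]>0$ because $\phi_j\le\phi_2$ on $\Gamma_j$. These facts are immediate when $\phi=L^0$. Thus $\mathcal Bf_0>0$.

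The quotient $\psi/f_0$ satisfies an elliptic equation with no zeroth-order term. A positive maximum of it would be attained on some $\Gamma_j$, where
\[
\mathcal B\psi=f_0\,\bb\cdot D(\psi/f_0)+(\psi/f_0)\,\mathcal Bf_0>0 .
\]
This is impossible. The same applies to $-\psi$, so $\psi=0$.
\end{proof}

\subsection{Existence of truncated solutions}

\begin{proposition}\label{prop:trunc}
Let $-J^{\rm d}<J_6<0<J_5<J^{\rm d}$. For all small $\varepsilon$, a truncated solution exists.
\end{proposition}

\begin{proof}
For $t\in[0,1]$, consider \eqref{fixed} for the states $L^{tJ_5}$ and $L^{tJ_6}$, with the arcs of Lemma \ref{lem:arcs}. Let $\mathcal T$ be the set of $t$ for which there is a solution satisfying \eqref{open}, with $U-\bar U\in\mathcal X_\alpha$ for some $\alpha>0$. Such solutions are smooth away from the corners by Lemma \ref{regularity}. The normal reflection $L^0$ shows that $0\in\mathcal T$.

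\step1 \emph{$\mathcal T$ is open.} Identify the domains $\mathcal Q$ by maps that fix $y_2$ and are affine in $y_1$. Since $\bar U$ solves \eqref{fixed} exactly near the corners, the problem for $U-\bar U$ defines a $C^1$ map from an open subset of $\mathcal X_\alpha$ to $\mathcal Y_\alpha$. This map and its derivative are continuous in $t$. Lemma \ref{lem:linear} and the implicit function theorem give the claim.

\step2 \emph{$\mathcal T$ is closed.} Let $t_i\in\mathcal T$ tend to $t>0$. The estimates of Section 3 apply to the corresponding solutions. Proposition \ref{prop:elliptic}, with $g$ a small constant, bounds $m$ away from $1$. By Proposition \ref{prop:strength} and \eqref{chain}, the functions $U$ are bounded in $C^1$, and \eqref{open} holds uniformly.

Consider the corner $X$ common to $\Sigma_5$ and $\Gamma_2$; the others are treated in the same way. The set $W_5\setminus C_5$ lies in its tangent sector at $X$. Let $\Psi$ be the barrier \eqref{barrier} for that sector, with $\bnu$ the normal of the arc at $X$. By \eqref{arc}, in a fixed small disc $B_{r_0}(X)$ we have \eqref{barrier2} for the matrix $A[\phi]$ and for the vectors $Z_j-\bx$ of state $(5)$.

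For large $N$, $\hat\phi-\phi_5-N\Psi\le0$ on the boundary of $(W_5\setminus C_5)\cap B_{r_0}(X)$. Suppose that this function has a positive maximum $f_*$ inside, and let $\chi=\phi_5+N\Psi+f_*$. By \eqref{tangent},
\[
E_j[\chi]\ge N\Psi+f_*+N\,D\Psi\cdot(Z_j-\bx)>0 .
\]
By Lemma \ref{lem:touch}, the maximum point lies in $\Omega$ and $A:D^2\Psi\ge0$ there. This contradicts \eqref{barrier2}. With Lemma \ref{lem:order} and \eqref{diff}, we conclude that
\[
0\le U-U^{(5)}\le Cr^{1+\alpha}\qquad\text{near the corner.}
\]

Apply Lemma \ref{regularity} to $(U(\by_0+r\,\cdot)-U(\by_0))/r$, where $r=r(\by_0)$. This gives $|D^nU|\le C_nr^{1-n}$ for $n\ge1$. Subtracting the equations for $U^{(5)}$, we see that $U-U^{(5)}$ solves a homogeneous linear problem whose coefficients have scale-invariant bounds. Schauder estimates give $|D^n(U-U^{(5)})|\le C_nr^{1+\alpha-n}$. So $U-\bar U$ is bounded in $\mathcal X_\alpha$, and a subsequential limit shows that $t\in\mathcal T$.
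\end{proof}

\subsection{Proofs of Theorems \ref{thm:exist} and \ref{thm:convex}}

\begin{proposition}[Compactness]\label{prop:compact}
Consider a sequence of solutions as in \S3.2, whose ends converge to the untruncated ends of the limit states. Along a subsequence, the functions $\hat\phi$ converge locally uniformly, and their gradients converge almost everywhere. The limit is the function $\hat\phi$ of a configuration that satisfies Definition \ref{def:adm}{\rm(i)--(iii)} and the last estimate of Theorem \ref{thm:convex}.
\end{proposition}

\begin{proof}
\step1 \emph{Away from the ends.} We may assume that the functions $\hat\phi$ converge locally uniformly and that the lenses converge to a convex set $\mathcal L\subseteq W_5\cap W_6$. This set contains both caps and a disc about the origin. Let $\Omega$ be its interior minus the caps. The boundary of $\Omega$ consists of the two ends and of two arcs $\Gamma_2\subset\{\eta>0\}$ and $\Gamma_4\subset\{\eta<0\}$.

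Call the end $\Sigma_l$ \emph{sonic} if $|P_l-O_l|\ge c_l$. In Proposition \ref{prop:elliptic}, take $g$ to be a small multiple of a cutoff function that vanishes near the sonic ends. This bounds $m$ away from $1$ outside any neighbourhood of those ends.

The limit of $w$ is positive on $\mathcal L\setminus\{P_5,P_6\}$, by Proposition \ref{prop:strength} and because $w\ge|\eta|$. Also $k$ is bounded above and below. So, near each point of $\cl\Omega\setminus(\Sigma_5\cup\Sigma_6)$, the functions $U$ are bounded in $C^1$ and satisfy \eqref{open} uniformly. By Lemma \ref{regularity} they converge smoothly there. It remains to show that $D\phi\to O_l$ at $\Sigma_l$. We take $l=5$.

\step2 \emph{A sonic end.} We work with the $i$-th solution and its own state $(5)$. Let $\psi=\phi-\phi_5$ and $x=\dist(\bx,\Sigma_5)+\delta_i$. Here $\Sigma_5$ is the limit end, and $\delta_i\to0$ bounds the distances of the $i$-th end and state from their limits. Then $0\le\psi\le Cx$. With the points $Z_j$ of state $(5)$, the inequalities $E_j\ge0$ and $m\le1$ give
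\begin{gather*}
(Z_j-\bx)\cdot D\psi\ge-\psi-C|D\psi|^2\qquad(j=2,4),\\
(\gamma+1)(\bx-O_5)\cdot D\psi\ge|\bx-O_5|^2-c_5^2\ge-Cx .
\end{gather*}
For small $x$, the three vectors on the left positively span the plane, by Lemma \ref{lem:arcs}. Hence $|D\psi|\le C_1(x+|D\psi|^2)$. So either $|D\psi|\le2C_1x$ or $|D\psi|\ge1/(2C_1)$.

By convexity, the points of the $i$-th closed domain within a small fixed distance of its end form a connected set. This set contains a point where $D\psi=0$, so the first alternative holds throughout it. In the limit, $|D\phi-O_5|\le C\dist(\bx,\Sigma_5)$.

\step3 \emph{A subsonic end, including detachment.} Here $\Sigma_5=\{P_5\}$, and \eqref{pde} is uniformly elliptic near $P_5$. Thus $|D^2\phi|^2\le-C\det D^2\phi$ there, so $u-iv$ is a bounded quasiregular map. By convexity, $\bn$ has a limit at $P_5$ along each $\Gamma_j$. So does $\bv=O_j+\ell\bn$, because $\sigma_j(\ell)=(\bx-O_j)\cdot\bn$. By Lemma \ref{lindelof}, $\bv$ is continuous at $P_5$.

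The tangent plane $L$ at $P_5$ belongs to $\mathcal C$. Since $\phi\ge\phi_5$, we have $L\ge\phi_5$ on the half-line $W_5\cap\{\eta=0\}$. This half-line contains the point $Y$ of Proposition \ref{prop:local}(i). By \eqref{key}, $L=\phi_5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Approximate $J_5$ and $J_6$ from within $(-J^{\rm d},J^{\rm d})$. Apply Proposition \ref{prop:trunc} with $\varepsilon\to0$ so fast that the truncating arcs tend to $\Sigma_5$ and $\Sigma_6$. Proposition \ref{prop:compact} gives a configuration with properties (i)--(iii), which we extend by (iv).

Since $\mathcal L\subseteq W_5\cap W_6$, Definition \ref{def:local} shows that $\bar\phi=\min\{\phi_2,\phi_4\}$ near $\mathcal L\setminus\{P_5,P_6\}$. Since $P_6$ lies to the left of $P_5$, the kinks of $\bar\phi$ are the four incident rays and the segment $[P_6,P_5]\subset\mathcal L$. The extension is thus continuous and is $C^1$ in $\mathcal L$. Its gradient jumps only across the incident rays and $\partial\mathcal L$, all of which are shocks. The divergence theorem gives \eqref{weak}.
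\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Use Lemma \ref{lem:order} and Propositions \ref{prop:convex} and \ref{prop:E}. For the last estimate, apply Proposition \ref{prop:compact} to a constant sequence.
\end{proof}

\begin{remark}
Suppose that in Definition \ref{def:adm} we take $\Sigma_l=C_l=\{P_l\}$ and do not prescribe $D\phi(P_l)$. The proof that $\phi\ge\phi_l$ is unchanged, and the end of Step 3 above gives $D\phi(P_l)=O_l$. So no such solution has a strong reflection at $P_l$. Compare \cite{E} for reflection by a wall.
\end{remark}

\section{Uniqueness and Stability of Admissible Solutions}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\phi$ and $\tilde\phi$ be admissible solutions, both redefined as $\min\{\phi_2,\phi_4\}$ outside their lenses. Tildes denote quantities of $\tilde\phi$. By \eqref{gen} and the group property, every constant state $L$ satisfies
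\begin{equation}\label{lower}
L^\vartheta(\bx)<L(\bx)\qquad\text{if }\vartheta>1\text{ and }L(\bx)\le\phi_2(\bx).
\end{equation}

\step1 We claim that $\phi^\vartheta<\tilde\phi$ on $\tilde{\mathcal L}$ for all $\vartheta>1$. This holds for large $\vartheta$, since $\phi^\vartheta\le\phi_2-h(\vartheta\rho_2)+h_2$. If the claim fails, there is $\vartheta>1$ such that $\phi^\vartheta\le\tilde\phi$ on $\tilde{\mathcal L}$, with a nonempty compact contact set. Let $\bx_0=O_2+s(\bx_1-O_2)$ be a contact point.

At each point of $\partial\tilde{\mathcal L}$ we have $\tilde\phi=\phi_j\le\phi_2$ for some $j$, and so $\phi^\vartheta\le\phi_j^\vartheta<\tilde\phi$ by \eqref{lower}. Thus $\bx_0$ is interior to $\tilde{\mathcal L}$, and $\tilde\phi$ is $C^1$ near it.

Next, $\phi_l^\vartheta<\phi_l\le\tilde\phi$ at $\bx_0$, by \eqref{lower} and Lemma \ref{lem:order}. So $\phi>\max\{\phi_5,\phi_6\}$ at $\bx_1$. Hence $\bx_1\notin\mathcal I\cup C_5\cup C_6$.

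\step2 Apply Lemma \ref{lem:touch} to $\phi$ at $\bx_1$, with $\chi=\tilde\phi^{1/\vartheta}$. Suppose that alternative (a) holds. Scaling back, we find that at $\bx_0$
\[
\tilde\rho\ge\vartheta\rho_j,\qquad|\tilde\bv-O_j^\vartheta|\le\ell(\tilde\rho,\vartheta\rho_j)<\ell(\tilde\rho,\rho_j),
\]
where $O_2^\vartheta=O_2$ and $O_4^\vartheta=O_4+(0,(s-1)d)$. Since $\tilde v\le v_4$, in both cases $|\tilde\bv-O_j|\le|\tilde\bv-O_j^\vartheta|$. Therefore $E_j[\tilde\phi]<0$ at $\bx_0$, contrary to Proposition \ref{prop:E}.

So $\bx_1\in\Omega$. Then $\tilde m(\bx_0)=m(\bx_1)<1$. Since $\tilde m\ge1$ in every cap that is not a single point, $\bx_0\in\tilde\Omega$. Near $\bx_0$, the functions $\phi^\vartheta\le\tilde\phi$ are thus smooth elliptic solutions of \eqref{pde}. By the strong maximum principle they coincide there. The contact set is therefore open in $\R^2$, which is impossible.

\step3 Letting $\vartheta\to1$ gives $\phi\le\tilde\phi$ on $\tilde{\mathcal L}$. The same inequality is trivial outside $\tilde{\mathcal L}$. Exchanging the two solutions proves uniqueness.

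\step4 Let data as in Theorem \ref{thm:exist} converge to data of the same kind. Passing to a subsequence, we may assume that their normalizations \eqref{normal} converge. The states $(5)$ are bounded, since $\sigma\le|P_5-O_j|$. Any subsequential limit $L$ of them belongs to $\mathcal C$ and vanishes at $P_5$. Its segment $[Z_2,Z_4]$ contains a point $Y'$ of the half-line $W_5\cap\{\eta=0\}$.

If $L\ne\phi_5$, then \eqref{key} gives $L-\phi_5>0$ at $Y'$ and $L-\phi_5<0$ at $Y$. This is impossible for an affine function that vanishes at the endpoint $P_5$ of the half-line. So the weak states converge, and so do their ends. Proposition \ref{prop:compact} and uniqueness now give the convergence of $\hat\phi$, and hence of the solutions $\min\{\hat\phi,\phi_1,\phi_3\}$. The convergence holds in $W^{1,p}_{\rm loc}$ because the gradients are uniformly bounded.
\end{proof}

\appendix
\section{Proofs for the Local Reflection Theory}

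\subsection{Proof of Lemma \ref{lem:shock}}
Let $r=\rho/\rho_j>1$, so that $\ell^2=2(h-h_j)\tanh(\frac12\ln r)$. Since $dh/d\ln\rho=c^2$ is nondecreasing, $\ln r$ is concave in $h$. Thus $\ell$ is the geometric mean of two concave functions of $h$. It is therefore concave, and its inverse $H_j$ is convex.

We have $q=\ell/(r-1)$, $\sigma=rq$, and $q^2=2(h-h_j)/(r^2-1)$. The inequalities
\begin{equation}\label{lax}
c_j^2(1-r^{-2})<2c_j^2\ln r\le2(h-h_j)\le2c^2\ln r<c^2(r^2-1)
\end{equation}
give $\sigma>c_j$ and $q<c$, and also $\sigma\to c_j$ as $r\to1$. Logarithmic differentiation of \eqref{ell} gives
\[
z=\frac{(r+1)c^2q}{rq^2+c^2}.
\]
Each of $q<z$ and $zq<c^2$ is thus equivalent to $q<c$. Also $\sigma_j'=(z-q)/\ell>0$, and $\sigma>\ell$.

Finally, $\ell(\rho,\rho_j)$ is homogeneous of degree $\frac{\gamma-1}2$, and $\partial_{\rho_j}\ell<0$. Euler's identity gives $c^2/z=\rho\,\partial_\rho\ell>\frac{\gamma-1}2\ell$. \qed

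\subsection{Proof of Lemma \ref{lem:collide}}
At $P_5$, state $(2)$ occupies a sector of opening $\omega\in(0,\pi)$ in the upper half-plane. Let $\bt$ be the unit vector along the incident shock, and let $\bp_i=O_i-P_5$. The pseudo-flow enters the sector with normal speed $q<c_2$ and leaves it with normal speed
\[
\sigma=q\cos\omega-(\bp_2\cdot\bt)\sin\omega>c_2 .
\]
Hence $\bp_2\cdot\bt<0$. The jump conditions give $\rho_2\bp_2-\rho_1\bp_1=(\rho_2-\rho_1)(\bp_2\cdot\bt)\bt$. Taking second components, $\rho_2v_2<\rho_1v_1$. In the same way $\rho_1v_1<\rho_4v_4$, which proves \eqref{collide}.

By the Bernoulli law, $v_4^2-v_2^2=2(h_2-h_4)\ge0$, so $v_4>0$. Condition \eqref{collide} is equivalent to $(v_4-v_2)(\rho_2+\rho_4)>(v_4+v_2)(\rho_2-\rho_4)$, that is, to $d>\ell(\rho_2,\rho_4)$. This gives $E_4[\phi_2]>0$, while $E_2[\phi_4]=H_2(d)+h_2-h_4>0$. If $v_2>0$, then \eqref{collide} and \eqref{lax}, with $r=\rho_2/\rho_4>1$, give $(r^2-1)v_2^2<v_4^2-v_2^2<(r^2-1)c_2^2$. \qed

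\subsection{Proof of Proposition \ref{prop:local}}
By reflection in the $\eta$-axis, it suffices to treat $u\ge0$.

\step1 A state in $\mathcal C$ of density $\rho$ has velocity at distance $\ell_j=\ell(\rho,\rho_j)$ from $O_j$. Since $d>\ell(\rho_2,\rho_4)$, there is a unique $\rho_0>\rho_2$ with $\ell_2+\ell_4=d$. It gives a state $L^0=v_0\eta-k_0$ with $v_2<v_0<v_4$. At the point $(0,v_0)$ we have $\phi_j-L^0=\ell_jq_j>0$ for both $j$. Since $v_0\eta$ is a convex combination of $\phi_2$ and $\phi_4$, it follows that $k_0>0$. Property (i) holds for $L^0$ because $z_j>q_j$.

Let $(\rho_0,\rho^*)$ be the maximal interval on which $|\ell_2-\ell_4|<d$. For each $\rho$ in it, there is exactly one $L_\rho\in\mathcal C$ with $u>0$. Put $\mu=\bn_2\cdot\bn_4$. Let $\Pi$ be the affine function with $\Pi(O)=0$ and $\Pi(Z_2)=\Pi(Z_4)=1$. Writing $P-O=a_2\bn_2+a_4\bn_4$, we have
\begin{equation}\label{coef}
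a_2+\mu a_4=q_2,\qquad\mu a_2+a_4=q_4,\qquad\Pi(P)=\frac{a_2}{z_2}+\frac{a_4}{z_4}.
\end{equation}
Use $h$ as the parameter. From $\bn_j\cdot\partial_hO=1/z_j$ and $\partial_hk=1+O\cdot\partial_hO$, we get $\partial_hL_\rho=\Pi-1$. Differentiating $L_\rho(P)=0$ gives $u\,\partial_h\xi^P=1-\Pi(P)$.

\step2 As $\rho\downarrow\rho_0$, we have $\mu\to-1$, and $a_2$, $a_4$, $\Pi(P)$, $\xi^P$ all tend to $+\infty$. Let $(\rho_0,\rho^{\rm d})$ be the maximal subinterval on which $\Pi(P)>1$. If $a_4=0$, then $\Pi(P)=q_2/z_2<1$, and similarly if $a_2=0$. So $a_2$ and $a_4$ remain positive as long as $\Pi(P)\ge1$.

On $(\rho_0,\rho^{\rm d})$, therefore, $\xi^P$ is positive and strictly decreasing. Since $\ell_j<|P-O_j|$, the value $\rho^{\rm d}$ is finite. If $\rho^{\rm d}=\rho^*$, then $\mu\to1$ as $\rho\uparrow\rho^{\rm d}$. Along a subsequence, \eqref{coef} then gives $q_2=q_4=a_2+a_4$ in the limit, and so $\lim\Pi(P)<1$. This is false. Hence $\rho^{\rm d}<\rho^*$, and $\Pi(P)=1$ at $\rho^{\rm d}$. We parametrize the states $L_\rho$, $\rho_0<\rho\le\rho^{\rm d}$, by $J=1/\xi^P\in(0,J^{\rm d}]$.

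\step3 For these states,
\begin{equation}\label{angle}
\mu z_4<z_2,\qquad\mu z_2<z_4 .
\end{equation}
Indeed, $\mu z_4\ge z_2$ would give $q_2=a_2+\mu a_4\ge z_2\Pi(P)\ge z_2$, and the other case is symmetric. The point $O+(P-O)/\Pi(P)$ lies in $(Z_2,Z_4)$ and in the wedge. As we move from it to $Z_2$, the quantity $\bn_4\cdot\bx$ decreases, by \eqref{angle}. Since $z_2>q_2$, we leave the wedge through its upper side before reaching $Z_2$. The same argument towards $Z_4$ completes the proof of (i).

\step4 Let $L\in\mathcal C$ have $u>0$. The vertex of $L^{J^{\rm d}}$ lies on its own segment $[Z_2,Z_4]$. By \eqref{key}, $L$ is negative at that vertex unless $L=L^{J^{\rm d}}$. So either $L=L^{J^{\rm d}}$, or $L$ has the same vertex as a unique $L^J$ with $0<J<J^{\rm d}$.

In the second case, $T=W_{L^J}\cap\{\Pi\ge1\}$ is a neighbourhood of $P$ in the wedge. By \eqref{key}, $L\le L^J$ on $T$. Both functions vanish at $P$, so $L\le L^J$ on all of $W_{L^J}$, and $W_{L^J}\subseteq W_L$. Finally, any other state with $u>0$ and density at most that of $L^J$ is some $L^{J'}$ with $J'<J$, and has a different vertex. \qed

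\subsection{Proof of Lemma \ref{lem:arcs}}
\step1 Let $J>0$. Since $a_2,a_4>0$, the wedge meets the cone spanned at $O$ by $\bn_2$ and $\bn_4$ in the quadrilateral with vertices $O$, $O+q_2\bn_2$, $P$, $O+q_4\bn_4$. If $\max_jz_jq_j<R^2\le|P-O|^2$, the circle $\partial B_R(O)$ meets this quadrilateral in an arc joining the two sides, or in $P$ alone. On this set, $-R\bnu=\bx-O=\sum_j\beta_j(Z_j-O)$ with $\beta_j>0$. Moreover,
\[
R\,(Z_j-\bx)\cdot\bnu\ge R^2-z_jq_j>0,\qquad\sum_j\beta_j(Z_j-\bx)=(\Pi(\bx)-1)(O-\bx).
\]
Taking the product of the identity with $\bnu$ gives $\Pi(\bx)>1$. Hence the cap lies in $T$, and $Z_2-\bx$ and $Z_4-\bx$ are independent, with $O-\bx$ a positive combination of them. Also $T\subset\{\xi>0\}$, since $P$, $Z_2$, $Z_4$ lie there. As $z_jq_j<c^2$, this proves the statements about sonic ends.

\step2 If $|P-O|\ge c$ or $J=0$, we take $\Sigma^\varepsilon$ on the circle with centre $O$ and radius $c-\varepsilon$. For $J=0$, we take its right-hand arc in the strip; the proof of \eqref{arc} is unchanged.

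If $|P-O|<c$, consider the vectors $\bm\omega$ that are positive combinations of $\bn_2,\bn_4$ and satisfy $\bm\omega\cdot(P-Z_j)>0$ for both $j$. They form an open convex cone. By \eqref{angle} and $\Pi(P)>1$, this cone contains
\[
D\Pi=\frac{(z_4-\mu z_2)\bn_2+(z_2-\mu z_4)\bn_4}{z_2z_4(1-\mu^2)} .
\]
By Step 1, it also contains $P-O$ when $|P-O|$ is near $c$. A partition of unity gives a unit vector $\bm\omega$ in the cone, continuous in $J$, that is parallel to $P-O$ when $|P-O|$ is near $c$.

Take $\Sigma^\varepsilon$ to be the arc near $P$ of the circle with centre $P-|P-O|\bm\omega$ and radius $|P-O|-\varepsilon$. As $\varepsilon\to0$, this arc shrinks to $P$ and $\bnu\to-\bm\omega$, uniformly in these $J\le\bar J$. Since $\bm\omega\cdot(P-O)>0$, the stated geometric properties hold for small $\varepsilon$. Finally, because $a_2,a_4>0$, the points of the wedge near $P$ are no farther from $O$ than $P$ is. So $m<1$ on the arc. \qed

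\section{Known Results Used in the Proofs}

\begin{lemma}[{\cite[Chapters 6, 12, 13]{GT}, \cite{LT}}]\label{regularity}
Let $U$ be a $C^2$ solution of $\mathsf a(\by,U,DU):D^2U=0$ in a disc, or in the part of a disc on one side of a smooth curve. In the second case, let $U$ be $C^2$ up to the curve and satisfy there either a smooth Dirichlet condition or, if the curve is horizontal, $U_{y_2}=g(y_1,U,U_{y_1})$. Assume that $\mathsf a$ is uniformly elliptic, and that $\mathsf a$ and $g$ are smooth, with all derivatives bounded. Then, in any smaller concentric disc, $U$ is smooth up to the curve. Each $C^n$ norm there is bounded in terms of $\|U\|_{C^1}$ and these data.
\end{lemma}

In our applications, the arguments of $\mathsf a$ and $g$ stay in a fixed compact subset of the open set where these functions are smooth and $\mathsf a$ is positive definite. A cutoff therefore reduces to the stated hypotheses.

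\begin{lemma}[\cite{L}]\label{mixed}
Let $\mathcal Q$ be as in \S4.1. Let $\mathsf a$ be smooth and positive definite on $\cl{\mathcal Q}$, and let $\bm\beta$ be smooth and strictly oblique on the closed horizontal sides. For smooth data, the problem with $\mathsf a:D^2f$ prescribed in $\mathcal Q$, $\bm\beta\cdot Df$ prescribed on the horizontal sides, and $f=0$ on the arcs has a solution in $C(\cl{\mathcal Q})$ that is smooth away from the corners.
\end{lemma}

\begin{lemma}[Rad\'o]\label{rado}
Let $\Omega$ be a Jordan domain, and let $f\in C(\cl\Omega)$ be a nonconstant analytic solution of an elliptic equation $A:D^2f=0$ with coefficients smooth in $\Omega$. If $\{f\ge0\}\cap\partial\Omega$ is connected, then $Df\ne0$ at every zero of $f$ in $\Omega$.
\end{lemma}

We recall the reason. Near a critical zero there are at least four nodal sectors of alternating sign. By the maximum principle, each positive sector is joined to $\partial\Omega$ within $\{f>0\}$. Two of them are then joined by a Jordan curve through the zero on which $f\ge0$. This curve encloses a negative sector, contrary to the minimum principle.

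\begin{lemma}[Lindel\"of]\label{lindelof}
Let $F$ be a bounded quasiregular map on a Jordan domain, continuous up to the boundary except at one point $P$. If $F$ has a limit at $P$ along each of the two boundary arcs, then $F$ extends continuously to $P$.
\end{lemma}

For holomorphic maps this is \cite[\S5.64]{T}, after a conformal mapping. In general, $F$ is a holomorphic function composed with a quasiconformal homeomorphism of the plane \cite[Chapter 5]{AIM}.

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec, and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
\bibitem{BCF} M. Bae, G.-Q. Chen, and M. Feldman, Prandtl--Meyer reflection configurations, transonic shocks, and free boundary problems, \emph{Mem. Amer. Math. Soc.} (2024); arXiv:1901.05916.
\bibitem{CCHLW} G.-Q. Chen, A. Cliffe, F. Huang, S. Liu, and Q. Wang, Global solutions of the two-dimensional Riemann problem with four-shock interactions for the Euler equations for potential flow, arXiv:2305.15224; \emph{J. Eur. Math. Soc.}, doi:10.4171/JEMS/1622.
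\bibitem{CF10} G.-Q. Chen and M. Feldman, Global solutions of shock reflection by large-angle wedges for potential flow, \emph{Ann. of Math.} 171 (2010), 1067--1182.
\bibitem{CF18} G.-Q. Chen and M. Feldman, \emph{The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures}, Princeton University Press, 2018.
\bibitem{CFX1} G.-Q. Chen, M. Feldman, and W. Xiang, Convexity of self-similar transonic shocks and free boundaries for the Euler equations for potential flow, \emph{Arch. Ration. Mech. Anal.} 238 (2020), 47--124.
\bibitem{CFX2} G.-Q. Chen, M. Feldman, and W. Xiang, Uniqueness and stability for the shock reflection-diffraction problem for potential flow, arXiv:1904.00114.
\bibitem{E} V. Elling, Non-existence of strong regular reflections in self-similar potential flow, \emph{J. Differential Equations} 252 (2012), 2085--2103.
\bibitem{EL05} V. Elling and T.-P. Liu, The ellipticity principle for self-similar potential flows, \emph{J. Hyperbolic Differ. Equ.} 2 (2005), 909--917.
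\bibitem{EL08} V. Elling and T.-P. Liu, Supersonic flow onto a solid wedge, \emph{Comm. Pure Appl. Math.} 61 (2008), 1347--1448.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{LZ} J. Li and Y. Zheng, Interaction of four rarefaction waves in the bi-symmetric class of the two-dimensional Euler equations, \emph{Comm. Math. Phys.} 296 (2010), 303--321.
\bibitem{L} G. M. Lieberman, Mixed boundary value problems for elliptic and parabolic differential equations of second order, \emph{J. Math. Anal. Appl.} 113 (1986), 422--440.
\bibitem{LT} G. M. Lieberman and N. S. Trudinger, Nonlinear oblique boundary value problems for nonlinear elliptic equations, \emph{Trans. Amer. Math. Soc.} 295 (1986), 509--546.
\bibitem{S} D. Serre, Multidimensional shock interaction for a Chaplygin gas, \emph{Arch. Ration. Mech. Anal.} 191 (2009), 539--577.
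\bibitem{T} E. C. Titchmarsh, \emph{The Theory of Functions}, 2nd ed., Oxford University Press, 1939.
\bibitem{ZZ} T. Zhang and Y. Zheng, Conjecture on the structure of solutions of the Riemann problem for two-dimensional gas dynamics systems, \emph{SIAM J. Math. Anal.} 21 (1990), 593--630.
\end{thebibliography}
\end{document}
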